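\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dH}{\dot{\mathcal H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Non-squeezing for the critical Klein--Gordon equation]{Symplectic non-squeezing for the critical Klein--Gordon equation on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
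We consider the defocusing Klein--Gordon equation
$$u_{tt}-\Delta u+u+u^p=0,\qquad x\in\T^d,\ t\in\R,$$
for $(d,p)=(3,3)$ and $(d,p)=(2,5)$. In both cases the symplectic phase space $H^{1/2}\times H^{-1/2}$ is critical. We prove that the equation has a global flow on this space, and that this flow has the non-squeezing property for all balls and all times. For $d=3$ this was known only for short times, for small data, or conditionally. The proof also gives global well-posedness and scattering for the quintic wave equation in the plane, for all data in the critical space.
\end{abstract}

\maketitle

\section{Introduction}

The cubic Klein--Gordon equation appeared around 1950 as a model for a self-interacting meson field, and in 1961 J\"orgens \cite{J} showed that its smooth solutions are global. We study it on the torus $\T^d=(\R/2\pi\Z)^d$, together with its planar analogue:
\begin{equation}\label{eq:KG}
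u_{tt}-\Delta u+u+u^p=0,\qquad (d,p)=(3,3)\ \text{ or }\ (2,5),
\end{equation}
with $u$ real. The symplectic phase space of \eqref{eq:KG} is $H^{1/2}\times H^{-1/2}$. This space is critical for the scaling when $p=\frac{d+3}{d-1}$, and \eqref{eq:KG} lists the two cases where this power is an odd integer.

The local theory at this regularity is due to Lindblad and Sogge \cite{LS}. For the cubic wave equation on $\R^3$, global well-posedness in $H^s\times H^{s-1}$ was obtained for $s>3/4$ by Kenig, Ponce and Vega \cite{KPV} and for $s>13/18$ by Roy \cite{Roy}. Dodson \cite{D} reached the critical space for radial data; see also \cite{SZ}, where the non-radial range $s>1/2$ is stated as an expectation. These results do not provide a flow for \eqref{eq:KG} on its phase space.

We identify the phase space with $\HH=L^2(\T^d;\C)$ through
$$z=\langle\nabla\rangle^{1/2}u+i\langle\nabla\rangle^{-1/2}u_t .$$
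For $z_*\in\HH$, $c\in\C$ and a unit vector $e\in\HH$, for instance a Fourier mode, let
$$B_r(z_*)=\{z : \|z-z_*\|<r\},\qquad \mathcal C_r(e,c)=\{z : |\langle z,e\rangle-c|<r\}.$$
Our main result is the following.

\begin{thm}\label{thm:main}
Equation \eqref{eq:KG} defines a global flow $\Phi_t$ on $\HH$, which is bounded on bounded sets. If $\Phi_t(B_{r_1}(z_*))\subset\mathcal C_{r_2}(e,c)$ for some $t\in\R$, then $r_1\leq r_2$.
\end{thm}

Gromov's theorem \cite{G} was first carried over to Hamiltonian PDEs by Kuksin \cite{K}, for flows which are compact perturbations of linear ones. His work and that of Bourgain \cite{B95} cover wave equations with powers smaller than those in \eqref{eq:KG}. Later results concern the cubic NLS equation \cite{B94,KVZ}, the KdV equation \cite{CKSTT} and the BBM equation \cite{Rou}. The cubic case of \eqref{eq:KG} was taken up by Mendelson \cite{M}. She proved non-squeezing for short times and for small data, and in general under the assumption of uniform Strichartz bounds. Theorem \ref{thm:main} removes these restrictions. Abbondandolo \cite{A} has recently shown that a symplectic diffeomorphism of a Hilbert space can squeeze a ball, so the existence of the flow alone would not be enough.

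We follow the plan used by Roum\'egoux \cite{Rou} for the BBM equation. There, after Bona and Tzvetkov \cite{BT}, the datum is cut at a high frequency. The tail is evolved separately on the whole time interval, and the rest is controlled by its energy. This works because the nonlinear part of the flow gains derivatives. For \eqref{eq:KG}, scaling forbids any gain in the interaction of the tail with itself. We show that a gain survives, uniformly in time, in all interactions with the finite energy part, if this part is measured by its flux through light cones. As a consequence, the finite energy part creates frequencies $N$ times larger than its own only with amplitude $e^{-cN}$. It stays decoupled from the tail during a time $2^N$, provided that the squared norm of the datum on about $\log N$ intermediate octaves is a small multiple of $1/N$. Every datum has such a gap, because the harmonic series diverges.

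Several other ideas are borrowed. The splitting goes back to Bourgain \cite{B98}, and the use of the energy of a truncated solution to \cite{I}. Lemma \ref{lem:weight} is a weighted estimate in the spirit of \cite{RV}, proved by complex interpolation as in \cite{S}. Conformal compactification is a classical way to scattering \cite{BSZ}. Uniform bounds are deduced from individual ones by concentration compactness, as in \cite{KM,D}, and we use the Lorentz invariant formulation of \cite{N2}.

Section \ref{sec:abstract} recalls an abstract theorem of Sukhov and Tumanov, which takes the place of Kuksin's. In section \ref{sec:KG} we prove the multilinear estimates and check the assumptions of this theorem. One step is a space-time bound for the massless equation on $\R^d$ (theorem \ref{thm:euclid}). For $d=2$ we know of no earlier proof of it, even for radial data.

\section{Hilbert scales and an abstract non-squeezing theorem}
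\label{sec:abstract}

Let $\HH$ be a complex Hilbert space with an orthonormal basis $(e_j)_{j\geq1}$, coordinates $z_j=x_j+iy_j$ and symplectic form $\omega=\sum dx_j\wedge dy_j$. Given positive numbers $\theta_j\to+\infty$, let $\HH_s$ be the space with squared norm $\sum\theta_j^{2s}|z_j|^2$. We consider a map $\Phi:\HH\to\HH$ with the following properties.

\begin{description}
\item[(H1)] $\Phi$ is a $C^1$ diffeomorphism which preserves $\omega$.
\item[(H2)] $\Phi$ is bounded on bounded sets.
\item[(H3)] There is $s_0>0$ such that, for $0\leq s\leq s_0$, the operators $d\Phi(z)$ and $d\Phi(z)^{-1}$ are bounded on $\HH_s$, uniformly for $z$ in bounded subsets of $\HH$.
\end{description}

\begin{thm}\label{thm:abstract}
Under these assumptions, $\Phi(B_{r_1}(z_*))\subset\mathcal C_{r_2}(e,c)$ implies $r_1\leq r_2$.
\end{thm}

\begin{proof}
For $e=e_1$ this is, up to translations, \cite[Theorem 3.1]{ST}. In general, let $r_2'>r_2$. By (H2), the image of the ball lies in $\mathcal C_{r_2'}(e',c)$ for some unit vector $e'$ in the span of finitely many basis vectors $e_1,\dots,e_n$. Compose $\Phi$ with a unitary map which sends $e'$ to $e_1$ and fixes $e_j$ for $j>n$. The assumptions are preserved, so $r_1\leq r_2'$.
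\end{proof}

\section{Application to the Klein--Gordon equation}
\label{sec:KG}

\subsection{Notation and Strichartz estimates}

Set $\alpha=\frac{d-1}2$, $m=1/\alpha\in\{1,2\}$ and $q=p+1$. Then
$$p=2m+1,\qquad q=2m(\alpha+1),\qquad \alpha q=d+1 .$$
Most of the work is done on $\R^{1+d}$, for the equation
\begin{equation}\label{eq:mu}
\Box u+\mu^2u+u^p=0,\qquad \Box=\partial_t^2-\Delta,\quad \mu\geq0 .
\end{equation}
We write $u[t]=(u(t),u_t(t))$ and $\dH^s=\dot H^s\times\dot H^{s-1}$. The norm of $\dH^{1/2}$ is $\|\cdot\|$, and $\|\cdot\|_r$ is the $L^r$ norm in space-time. Functions given on a time interval are extended by zero. The dilation $u^\lambda=\lambda^\alpha u(\lambda t,\lambda x)$ preserves $\|u[0]\|$ and $\|u\|_q$, and changes $\mu$ into $\lambda\mu$. We denote by $\Box^{-1}$ the retarded inverse of $\Box$.

The \emph{spectrum} of a function is the support of its Fourier transform in $x$. The multiplier $P_{\leq N}$ has symbol $\varphi_0(\xi/N)$, where $0\leq\varphi_0\leq1$ is smooth, radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. We put $P_{>N}=1-P_{\leq N}$ and $P_N=P_{\leq N}-P_{\leq N/2}$. The letters $N,K,R,A$ stand for powers of $2$.

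A datum $f=(f_0,f_1)\in\dH^{1/2}$ is \emph{regular} if $\nabla f_0,f_1\in H^\infty$, and if $f_0\in L^2$ when $\mu>0$. The power $p$ is energy subcritical, so regular data have global smooth solutions of finite energy, with $\nabla_{t,x}u\in C(\R;H^\infty)$. Smooth data on a torus or a sphere also have global smooth solutions.

For $\frac13\leq s\leq\frac23$ let $S_s=L^a_tL^b_x$, where $\frac1a=\frac{\alpha s}{\alpha+1}$ and $\frac1b=\frac12-\frac s{\alpha+1}$. Thus $S_{1/2}=L^q$. The Strichartz estimates \cite{S,GV} read
\begin{multline}\label{eq:str}
\sup_t\|u[t]\|_{\dH^s}+\|u\|_{S_s}+\big\||\nabla|^{s-\frac12}u\big\|_q+\big\||\nabla|^{s-\frac32}u_t\big\|_q\\
\lesssim\|u[0]\|_{\dH^s}+\|\Box u\|_{S_{1-s}'} .
\end{multline}
H\"older's inequality gives $\|Vh\|_{S'_{1-s}}\leq\|V\|_{\alpha+1}\|h\|_{S_s}$, and $\|u^{p-1}\|_{\alpha+1}=\|u\|_q^{p-1}$. Cutting time into intervals where these norms are small, one obtains three standard facts.
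\begin{itemize}
\item[(S1)] If $\Box u+Vu=0$, the left side of \eqref{eq:str} is at most $C(\|V\|_{\alpha+1})\|u[0]\|_{\dH^s}$.
\item[(S2)] For $\mu=0$, two solutions with $L^q$ norms at most $B$ satisfy $\|u-u'\|_q+\sup_t\|u[t]-u'[t]\|\leq C(B)\|u[0]-u'[0]\|$.
\item[(S3)] For $\mu=0$, small data have global solutions with $\|u\|_q\leq1$.
\end{itemize}
By finite speed of propagation, \eqref{eq:str}, (S1) and (S2) also hold for $\Box+1$ on $\T^d$, on bounded time intervals and with inhomogeneous Sobolev norms.

\subsection{Multilinear estimates}

For $\beta\in C_c^\infty(\R^d\setminus\{0\})$ let $k_\beta(t,\cdot)$ be the kernel of the multiplier $e^{-it|\xi|}\beta(\xi)$. By stationary phase,
$$|k_\beta(t,x)|\lesssim\langle t\rangle^{-\alpha}\,\Xi(t,x),\qquad \Xi(t,x)=\langle|t|-|x|\rangle^{-10}.$$
Both $P_1\Box^{-1}$ and $|\nabla|^{-1}\partial_tP_1\Box^{-1}$ are convolutions with kernels $\one_{t>0}\operatorname{Re}k_\beta$.

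Choose a smooth function $\psi$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\int\psi=\int t\psi=0$. Then $\chi(t)=\psi(t)-\psi(2t)$ is supported in $[\frac12,2]$ and
\begin{equation}\label{eq:moments}
\int\chi\,dt=\int t\chi\,dt=0 .
\end{equation}
We have $\one_{t>0}k_\beta=\sum_{R\geq1}\KK_R$, where $\KK_1=\one_{t>0}\psi(t)k_\beta$ and $\KK_R=\chi(t/R)k_\beta$ for $R\geq2$. With $\Xi_R=\one_{[0,2R]}(t)\,\Xi$, we have $|\KK_R|\lesssim R^{-\alpha}\Xi_R$.

\subsubsection{A weighted estimate}

The energy flux controls the norm
$$\|a\|_Y^q=\sup_{t_0,\,x_0,\,D>0}\ \frac1D\int_{||t-t_0|-|x-x_0||\leq D}|a|^q\,dt\,dx .$$
Let $W=Y+L^q$. These norms are monotone and translation invariant, and
\begin{equation}\label{eq:Y}
\|a^\lambda\|_Y=\lambda^{1/q}\|a\|_Y,\qquad \Xi*|a|^q\lesssim\|a\|_W^q,\qquad \|P_{\leq N}a\|_Y\lesssim N^{1/q}\|a\|_W
\end{equation}
for $N\geq1$. For the last bound, note that $|P_{\leq N}a|^q\lesssim\Psi_N*_x|a|^q$ with $\Psi_N=N^d\langle Nx\rangle^{-10}$, and that the integral of $\Psi_N$ over any sphere is $O(N)$. On a given time interval we set
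$$\|h\|_*=\sup_{\|a\|_W\leq1}\big\||a|^mh\big\|_2,\qquad \|h\|_X=\sup_t\|h[t]\|+\|h\|_*+\big\||\nabla|^{-1}h_t\big\|_* .$$
By H\"older's inequality and its converse, $\|h\|_q\leq\|h\|_*$ and
\begin{equation}\label{eq:holder}
\iint|a_1\cdots a_{2m}\,h\,h'|\leq\|a_1\|_W\cdots\|a_{2m}\|_W\|h\|_*\|h'\|_* .
\end{equation}

\begin{lem}\label{lem:weight}
On an interval $[t_0,t_1]$, let $h$ have spectrum in $\{|\xi|\geq1\}$ and solve $\Box h=P_{>1}(F+F')$, where $|F|\leq|b|^mf$. Then
$$\|h\|_X\lesssim\|h[t_0]\|+\|b\|_W^m\|f\|_2+\|P_{>1}F'\|_{L^1_tL^2_x}.$$
Moreover, for any $v$ and any $K\geq1$,
\begin{equation}\label{eq:gain}
\big\||a|^mP_{>K}v\big\|_2\lesssim K^{-m/q}\|a\|_Y^m\big(\|v[t_0]\|+\|\Box v\|_{q'}\big).
\end{equation}
The constants do not depend on the interval.
\end{lem}

Every $F\in L^{q'}$ has the required form, with $b=|F|^{1/p}$ and $\|b\|_q^m\|f\|_2=\|F\|_{q'}$.

\begin{proof}
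We first show that
\begin{equation}\label{eq:unit}
\big\||a|^m\big((\one_{t>0}k_\beta)*F\big)\big\|_2\lesssim\|a\|_W^m\|b\|_W^m\|f\|_2 .
\end{equation}
We normalize $a$ and $b$ and replace both by $|a|+|b|$. By approximation, we may then assume that $a=b\geq0$ is a simple function with bounded support. On $L^2(\{a>0\})$ consider the analytic family
$$T_\zeta f=a^{m\zeta}\sum_RR^{\zeta-1}\KK_R*(a^{m\zeta}f).$$
If $\operatorname{Re}\zeta=0$, the convolution has a bounded multiplier, because $\widehat\chi(0)=0$ gives $\sum_R|\widehat\chi(R\tau)|\lesssim1$. If $\operatorname{Re}\zeta=\alpha+1$, the kernel of $T_\zeta$ at two space-time points $y,y'$ is $O(a(y)^{q/2}\,\Xi(y-y')\,a(y')^{q/2})$. By the Cauchy--Schwarz inequality, $\|T_\zeta\|\lesssim\sup\Xi*a^q\lesssim1$. Stein's interpolation theorem at $\zeta=1$ gives \eqref{eq:unit}.

The kernel $k_{|\beta|^2}$ is the sum of $\one_{t>0}k_{|\beta|^2}$ and its adjoint. So the $TT^*$ argument gives $\||a|^m(k_\beta*_xg)\|_2\lesssim\|a\|_W^m\|g\|_{L^2}$. This bound, its adjoint and \eqref{eq:unit} prove the first estimate for $P_1h$ when $F'=0$.

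By dilation the same holds for $P_Nh$, with an extra factor $N^{-m/q}$ for each weight which is measured in $Y$. Summing over $N>K$ gives \eqref{eq:gain}. For the first estimate, split each weight into its $Y$ part and its $L^q$ part. The terms which contain a $Y$ part can be summed over $N\geq1$. The others are bounded by H\"older's inequality and \eqref{eq:str}. Finally, $F'$ is handled by Minkowski's inequality.
\end{proof}

\subsubsection{A uniformly local estimate}

The finite energy part of a solution need not be small in $L^q$ on long intervals. We need a norm in which it is small and which can be iterated. Fix
$$\eps=\tfrac1{10},\qquad \nu=(1-\eps)q+2\eps=q-2m\eps\in(p,q),$$
and a parameter $T>0$. No constant below depends on $T$.

\begin{defn}
For $0<D\leq L$ let $\Gamma(L,D)=\{|x|\leq L,\ |t+|x||\leq D\}$. We denote by $\|f\|_\MM$ the least $C$ such that $\iint|f|\leq CT$ and
$$\iint_\Gamma|f|\leq CL^\eps D^{1-\eps}$$
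for every translate $\Gamma$ of every $\Gamma(L,D)$. We set $\|h\|_\ZZ=\sup_{\lambda>0}\lambda\|\one_{|h|>\lambda}\|_\MM^{1/\nu}$.
\end{defn}

This is a supremum of weak $L^\nu$ quasi-norms, so it is equivalent to a norm. For $h$ supported in $0\leq t\leq T$, H\"older's inequality gives
\begin{equation}\label{eq:seed}
\|h\|_\ZZ\lesssim\|h\|_Y+\|h\|_{L^\infty_tL^q_x}+\|h\|_{L^\infty_tL^2_x}.
\end{equation}
Also $\|h^\lambda\|_\ZZ=\lambda^{(1-2\eps)/\nu}\|h\|_\ZZ$, where $T$ is replaced by $T/\lambda$ on the left.

We call a set $E$ \emph{$A$-thin} if $\Xi_R*\one_E\lesssim A^{\alpha+1}(1+R/A)^\eps$ for all $R\geq1$, with a fixed constant. In the next two lemmas we are given, for finitely many $R\geq2$, a number $c_R\geq0$ and a bounded $A_R$-thin set $E_R$. We put
$$e_R^2=\min(R,A_R)c_R^2|E_R|,\qquad \Theta=\sum_RR\min(R,A_R)c_R^2\one_{E_R},$$
so that $\iint\Theta=\sum Re_R^2$.

A \emph{wave of scale $R$} is a sum of $O(1)$ terms $(\theta(t/R)k_\beta)*F$. Here $|F|\lesssim c_R\one_{E_R}$, the function $\theta$ is smooth and supported in $[\frac12,2]$, and $(\theta,\beta)$ ranges over a fixed finite set. The wave is \emph{balanced} if each $\theta$ has integral zero. The \emph{trace} of a function $g$ is $G(x)=g(-|x|,x)$.

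We shall use the following remark twice. Let $\Lambda$ be self-adjoint or skew-adjoint, and let $\lambda_R$ be a constant multiple of $R^{-1}$ or of $R^{-1/2}$. Then
\begin{equation}\label{eq:orth}
\|\Lambda^{\pm1}f_R\|_{L^2}\lesssim\lambda_R^{\pm1}b_R\quad\Longrightarrow\quad\Big\|\sum f_R\Big\|_{L^2}^2\lesssim\sum b_R^2 .
\end{equation}
Indeed $|\langle f_R,f_{R'}\rangle|\lesssim\min(\lambda_R/\lambda_{R'},\lambda_{R'}/\lambda_R)\,b_Rb_{R'}$.

\begin{lem}\label{lem:waves}
A wave $g_R$ of scale $R$ with trace $G_R$ satisfies
$$\|g_R\|_{L^\infty_tL^2_x}+R^{-1/2}\|g_R\|_2+\|\nabla G_R\|_{L^2}\lesssim e_R .$$
If the waves $g_R$ are balanced, then $\|\sum g_R\|_2^2\lesssim\iint\Theta$.
\end{lem}

\begin{proof}
Let $E$ be $A$-thin and $|F|\leq\one_E$. Expand the squared $L^2$ norm of $\int k_\beta(-t)*_xF(t)\,dt$ as an integral in $(t,t')$. By Plancherel's theorem, the region $|t-t'|\leq A$ contributes $O(A|E|)$. By symmetry and the pointwise bound on the kernel, the rest contributes at most a constant times
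$$|E|\sum_{R\geq\max(1,A)}R^{-\alpha}\sup\Xi_R*\one_E\lesssim A|E| .$$
If $E$ lies in a time interval of length $2R$, we also have the bound $O(R|E|)$. Hence
$$\|g_R(t)\|_{L^2}^2\lesssim\min(R,A_R)\,c_R^2\,\big|E_R\cap([t-2R,t]\times\R^d)\big|,$$
which gives the first two bounds.

Both $\partial_tg_R$ and $R\,\Box g_R$ are waves of scale $R$, and $g_R$ vanishes in the distant past. The energy identity in $\{t<-|x|\}$ therefore gives
$$\|\nabla G_R\|_{L^2}^2\leq2\|\partial_tg_R\|_2\|\Box g_R\|_2\lesssim e_R^2 .$$
Finally, $\Lambda=\partial_t+i|\nabla|$ maps $\theta(t/R)k_\beta$ to $R^{-1}\theta'(t/R)k_\beta$. If $\int\theta=0$, then $\theta$ has a primitive supported in $[\frac12,2]$. So \eqref{eq:orth} applies with $\lambda_R=R^{-1}$ and $b_R=R^{1/2}e_R$.
\end{proof}

\begin{lem}\label{lem:morrey}
If $|F_R|\leq c_R\one_{E_R}$ and $g=\sum_{R\geq2}\KK_R*F_R$, then $\big\||g|^2\big\|_\MM\lesssim\|\Theta\|_\MM$.
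\end{lem}

\begin{proof}
Let $\|\Theta\|_\MM=1$. Lemma \ref{lem:waves} gives $\iint|g|^2\lesssim T$. It is enough to prove
\begin{equation}\label{eq:annulus}
\iint_{L\leq|x|\leq2L,\ |t+|x||\leq D}|g|^2\lesssim L^\eps D^{1-\eps},\qquad 1\leq D\leq L,
\end{equation}
for any $\beta$ and any $\chi$ satisfying \eqref{eq:moments}. Indeed, the hypotheses are translation invariant. If $D\geq1$, then $\Gamma(L,D)$ is covered by the regions in \eqref{eq:annulus} with radii $D,2D,4D,\dots$ and by $O(1)$ translates of the first one. If $D<1$, cover $\Gamma(L,D)$ by the unit cubes of a grid. Each cube meets it in measure $O(D\min(1,L)^d)$. On each cube we bound $\sup|g|$ by Sobolev's inequality. The derivatives of $g$ are finite sums of functions of the same form as $g$, so the previous case gives the bound $D\min(1,L)^d(1+L)^\eps\lesssim L^\eps D^{1-\eps}$.

We divide the scales into groups. One group consists of all $R\leq L$, and each $R>L$ is a group by itself. For a given group let $L_*=\max(L,R)$. We show that its contribution to \eqref{eq:annulus} is
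\begin{equation}\label{eq:group}
O\big(LL_*^{\eps-1}D^{1-\eps}\big).
\end{equation}
The square roots of these bounds can then be summed. From now on all sums, including the one defining $\Theta$, run over one group. For balanced waves $g_R$ with traces $G_R$, lemma \ref{lem:waves} and Sobolev's inequality in $t$ give
\begin{equation}\label{eq:crude}
\iint_{|t|\leq5L}\Big|\sum g_R\Big|^2+\int_{|x|\leq3L}\Big|\sum G_R\Big|^2\lesssim\frac L{L_*}\iint\Theta .
\end{equation}
In the same way, $\|G_R\|_{L^2(|x|\leq3L)}\lesssim L^{1/2}e_R$.

Subsets of thin sets are thin, so we may cut the sources $F_R$ into pieces and restrict $E_R$ and $\Theta$ accordingly. Consider first the piece where $|t+|x||\leq2D$. Only times $|t|\leq5L_*$ matter, so we may assume that it lies in $\Gamma(7L_*,2D)$. Then \eqref{eq:crude} gives \eqref{eq:group}.

For the remaining piece we work on each cone $t=s-|x|$ with $|s|\leq D$, and then integrate in $s$. After a translation we have $s=0$, and $|t+|x||\geq D$ on the sources. Let $G_R$ be the trace of $\KK_R*F_R$. Let $\zeta$ be a smooth function of $x/L$, equal to $1$ for $L\leq|x|\leq2L$ and supported in $L/2\leq|x|\leq3L$. Only the times $-5L_*\leq t\leq-L_*/2$ contribute to $\zeta G_R$. At these times $Q=t^2-|x|^2$ satisfies $|Q|\geq DL_*/2$ on the sources. We cut them further into the pieces
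$$D'L_*\leq|Q|<2D'L_*,\qquad D'=D/2,\ D,\ 2D,\dots$$
Such a piece lies in $\Gamma(CL_*,CD')$ if $D'\leq L_*$, and in a ball of radius $C(D'L_*)^{1/2}$ otherwise. In both cases $\iint\Theta\lesssim L_*^\eps D'^{1-\eps}$ on it. Thus \eqref{eq:group} follows, by summing over $D'$, once we prove for each piece that
\begin{equation}\label{eq:far}
\Big\|\zeta\sum G_R\Big\|_{L^2}^2\lesssim\frac L{D'L_*}\iint\Theta .
\end{equation}

Write $D'L_*F_R=Q\widetilde F_R$, with $|\widetilde F_R|\leq|F_R|$. For $t=-|x|$ and $y=(y_0,y')$ we have
$$Q(t-y_0,x-y')=2|x|y_0+2x\cdot y'+Q(y).$$
Integration by parts in $\xi$ gives, for some symbols $\beta_1,\beta_2$,
$$y'k_\beta(y)=y_0k_{\beta\xi/|\xi|}(y)+k_{i\nabla\beta}(y),\qquad Q(y)k_\beta(y)=y_0k_{\beta_1}(y)+k_{\beta_2}(y).$$
Let $\chi_1(t)=t\chi(t)$, and let $J_R$ be the trace of
$$\big(\chi_1(t/R)k_\beta\big)*\widetilde F_R+\frac x{|x|}\cdot\Big(\big(\chi_1(t/R)k_{\beta\xi/|\xi|}\big)*\widetilde F_R\Big).$$
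We obtain $D'L_*G_R=2R|x|J_R+\cdots$. Here the dots stand for traces of waves of scale $R$ multiplied by $R$, $|x|$ or $x_j$. These waves are balanced, by \eqref{eq:moments}.

Next let $G_R'$ be the trace of $g'=(\chi_1(t/R)k_{\beta/|\xi|^2})*\widetilde F_R$. For $x\neq0$, the function $\Delta G'_R$ is the trace of
$$\Delta g'+g'_{tt}-2\frac x{|x|}\cdot\nabla g'_t-\frac{d-1}{|x|}g'_t .$$
Each derivative falling on $\chi_1(t/R)$ gives a factor $1/R$. Hence $R|x|\Delta G_R'=-2R|x|J_R+\cdots$, with the same meaning of the dots. Adding the two identities, we get
$$\zeta G_R=H_R+\frac\zeta{D'}\sum_\kappa\kappa(x/L)\,G_{R,\kappa},\qquad H_R=-\frac{R|x|\zeta}{D'L_*}\Delta G_R' ,$$
where $\kappa$ runs over $1,|x|,x_1,\dots,x_d$ and the $G_{R,\kappa}$ are traces of balanced waves. Since $D'\geq1/2$, the sum over $R$ of the last terms obeys \eqref{eq:far}, by \eqref{eq:crude}.

Let $\Lambda=(L^{-2}-\Delta)^{1/2}$. The first formula and lemma \ref{lem:waves} give $\|\Lambda H_R\|_{L^2}\lesssim e_R$. The second formula and an integration by parts give
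$$\|\Lambda^{-1}H_R\|_{L^2}\lesssim\frac{RL}{D'L_*}\|\nabla G'_R\|_{L^2}\lesssim\frac{RL}{D'L_*}e_R .$$
We apply \eqref{eq:orth} with $\lambda_R^2=D'L_*/(RL)$ and $b_R=e_R/\lambda_R$, and \eqref{eq:far} follows.
\end{proof}

\begin{prop}\label{prop:multi}
Let $f_1,\dots,f_p$ be bounded and supported in $0\leq t\leq T$. Let each $\mathcal B_j$ be $Y$ or $\ZZ$, with at least one of them equal to $\ZZ$. Then
$$\sum_{N\geq1}\big\|P_N\Box^{-1}(f_1\cdots f_p)\big\|_\ZZ\lesssim\prod_j\|f_j\|_{\mathcal B_j}.$$
\end{prop}

\begin{proof}
The dilation with $\lambda=1/N$ multiplies the norms of $Y$ and $\ZZ$ by negative powers of $N$. So it suffices to treat $N=1$, with all the norms equal to $1$. The product is then $O(a^{2m}h+h^{2m+1})$, with $a,h\geq0$ and $\|a\|_Y+\|h\|_\ZZ\lesssim1$. We split it into two functions $F$, one for each term of this bound.

For $\lambda\in2^\Z$ let $E^\lambda=\{\lambda<h\leq2\lambda\}$, so that $\|\one_{E^\lambda}\|_\MM\lesssim\lambda^{-\nu}$. Let $g_\lambda=(\one_{t>0}k_\beta)*(F\one_{E^\lambda})$. We have $\alpha(\nu-2)=1.8$. Define $s_-<\nu<s_+$ by $\alpha(s_\pm-2)=1.8\pm0.1$. We claim that
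\begin{equation}\label{eq:level}
\big\||g_\lambda|^s\big\|_\MM\lesssim\lambda^{s-\nu},\qquad s=s_\pm .
\end{equation}
Given $\lambda_0$, we sum the $g_\lambda$ by Minkowski's inequality, with $s=s_-$ for $\lambda>\lambda_0$ and $s=s_+$ for $\lambda\leq\lambda_0$. Chebyshev's inequality then gives $\|\one_{|\sum g_\lambda|>\lambda_0}\|_\MM\lesssim\lambda_0^{-\nu}$, which is the desired bound.

To prove \eqref{eq:level} we write the support of $F\one_{E^\lambda}$ as a disjoint union of $A$-thin sets $E^\lambda_A$ on which $|F|\lesssim\lambda/A$.
\begin{itemize}
\item If $|F|\lesssim a^{2m}h$, take $E_A^\lambda=E^\lambda\cap\{1/A<a^{2m}\leq2/A\}$ for $A\in2^\Z$. Then $\sum_AA^{-\alpha-1}\,\Xi*\one_{E^\lambda_A}\leq\Xi*a^q\lesssim1$.
\item If $|F|\lesssim h^{2m+1}$, take only $A=\lambda^{-2m}$ and $E_A^\lambda=E^\lambda$. Then $\Xi_R*\one_{E^\lambda}\lesssim R^\eps\lambda^{-\nu}=A^{\alpha+1}(R/A)^\eps$.
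\end{itemize}
We have $g_\lambda=\sum_{\rho\in2^\Z}g^\rho$, where
$$g^\rho=\sum_{A\geq1/\rho}\KK_{\rho A}*\big(F\one_{E_A^\lambda}\big).$$
In both cases
$$\|g^\rho\|_\infty\lesssim\lambda\rho^{-\alpha}(1+\rho)^\eps,\qquad \big\||g^\rho|^2\big\|_\MM\lesssim\lambda^{2-\nu}\rho\min(1,\rho).$$
The first bound follows from $|\KK_R|\lesssim R^{-\alpha}\Xi_R$. For the terms with $\rho A\geq2$, the second bound is lemma \ref{lem:morrey}, with $\Theta\lesssim\lambda^2\rho\min(1,\rho)\one_{E^\lambda}$. The restriction to bounded sets and finitely many scales is removed by Fatou's lemma. The term with $\rho A=1$ is $O(\lambda\min(1,\rho))$ pointwise and $O(\lambda^{1-\nu}\rho)$ in $\MM$, since $\KK_1\in L^1$. So it obeys the same bound.

It follows that
$$\big\||g^\rho|^s\big\|_\MM\lesssim\lambda^{s-\nu}\begin{cases}\rho^{2-\alpha(s-2)}&\text{if }\rho\leq1,\\ \rho^{1-(\alpha-\eps)(s-2)}&\text{if }\rho\geq1.\end{cases}$$
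The first exponent is at least $0.1$, and the second is at most $1-0.8\cdot1.7<0$. Summing over $\rho$ gives \eqref{eq:level}.
\end{proof}

\subsection{Hamiltonian formalism for the Klein--Gordon equation}

In the variable $z$ of the introduction, \eqref{eq:KG} becomes
$$iz_t=\langle\nabla\rangle z+\langle\nabla\rangle^{-1/2}\big(\langle\nabla\rangle^{-1/2}\operatorname{Re}z\big)^p .$$
The right side is the gradient of $\int_{\T^d}\frac12(u_t^2+|\nabla u|^2+u^2)+\frac1qu^q$, and
$$\omega(z,z')=\operatorname{Im}\int_{\T^d}\bar zz'=\int_{\T^d}(uu'_t-u_tu').$$
As a basis we take the normalized exponentials $e^{ik\cdot x}$, with weights $\theta=\langle k\rangle$. Then $\HH_s$ corresponds to $H^{1/2+s}\times H^{-1/2+s}$. The equation linearized along a solution $u$ is
\begin{equation}\label{eq:lin}
\Box h+h+pu^{p-1}h=0 .
\end{equation}
Its flow preserves $\omega$. This is an integration by parts for smooth $u$ and $h$, and it extends to $u\in L^q$ by (S1) and density.

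\subsection{Verification of (H1)}

\subsubsection{Local well-posedness}

By \eqref{eq:str} and the contraction principle, each $z\in\HH$ has a local solution, unique in $L^q$ and continuous with values in $\HH$. Suppose that this solution lies in $L^q([-T,T]\times\T^d)$. The Duhamel equation is polynomial in $u\in L^q$, and its linearization is invertible by the argument which gives (S1). By the implicit function theorem, nearby data have solutions on $[-T,T]$ which depend smoothly on the data, and $d\Phi_t$ is the flow of \eqref{eq:lin}. So (H1) reduces to global existence in $L^q_{loc}$.

\subsubsection{Global well-posedness}

The next proposition is the splitting argument. The tail is not assumed to be small, because we shall need large tails for (H2).

\begin{prop}\label{prop:gap}
For each $B\geq1$ there are $\gamma>0$ and $N_0$ with the following property. Let $N\geq N_0$, $1\leq T\leq2^N$ and $\mu^2T\leq N^{-2}$. Let $u$ solve \eqref{eq:mu} with a regular datum $f$ such that
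$$\|f\|\leq B,\qquad \mu\|f_0\|_{L^2}^2\leq B^2,\qquad \big\|\one_{[N^{-1},N^{40}]}(|\nabla|)f\big\|^2\leq\gamma/N .$$
Assume that the solution $v$ of $\Box v+v^p=0$ with datum $P_{>N^{39}}f$ has norm at most $B$ in $L^q([0,T]\times\R^d)$. Then $\|u\|_{L^q([0,T]\times\R^d)}\leq C(B)T^{1/q}$.
\end{prop}

\begin{proof}
Let $I=P_{\leq N}$, $w=Iu$ and $K=N^{13}$. We write $\lesssim_B$ when constants depend on $B$.

\smallskip
\emph{Step 1: the tail.} Let $\tilde v=P_{>K}v$. By lemma \ref{lem:weight}, $\|\tilde v\|_X\lesssim_B1$. If $a$ has spectrum in $\{|\xi|\leq4N\}$, then H\"older's inequality, \eqref{eq:Y} and \eqref{eq:gain} give
\begin{equation}\label{eq:tail}
\begin{aligned}
\iint|a||b|^{2m-1}\tilde v^2&\leq\big\||a|^m\tilde v\big\|_2^{1/m}\big\||b|^m\tilde v\big\|_2^{2-1/m}\\
&\lesssim_B(N/K)^{1/q}\|a\|_W\|b\|_W^{2m-1},
\end{aligned}
\end{equation}
and $(N/K)^{1/q}\leq N^{-2}$. We also claim that
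\begin{equation}\label{eq:tail2}
\|\Box\tilde v+\tilde v^p\|_{q'}\lesssim_BN^{-2}.
\end{equation}
With $v_2=P_{>K^2}v$ we have
$$\Box\tilde v+\tilde v^p=(\tilde v^p-v^p)+P_{\leq K}(v^p-v_2^p)+P_{\leq K}(v_2^p).$$
Since $\|v[0]\|_{\dH^{1/3}}\leq BK^{-1/2}$, (S1) gives $\||\nabla|^{-1/6}v\|_q\lesssim_BK^{-1/2}$. Hence $\|v-\tilde v\|_q+\|v-v_2\|_q\lesssim_BK^{-1/6}$, which bounds the first two terms. For the third, let $\|\phi\|_q=1$. The computation \eqref{eq:tail}, with $a=P_{\leq K}\phi$ and with $v_2$ in place of $b$ and $\tilde v$, gives $\iint|P_{\leq K}\phi||v_2|^p\lesssim_BK^{-1/q}$. This proves \eqref{eq:tail2}.

\smallskip
\emph{Step 2: the decomposition.} Define $U_1=P_{\leq1}u$ and, for $n\geq2$,
$$H_n=\sum_{n_1+\dots+n_p=n}U_{n_1}\cdots U_{n_p},\qquad U_n=-P_{>1}\Box^{-1}H_n\quad\text{on }[0,T].$$
Each $U_n$ is bounded and has spectrum in $\{|\xi|\leq2n\}$. For $n\geq2$ it is $C^1$ in time with values in $L^2$. Let $U$ and $H$ be the sums of the $U_n$ and of the $H_n$ over $n\leq N/200$. Define $\sigma$ by
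$$u=U+\tilde v+\sigma .$$
Then $U$ has spectrum in $\{|\xi|\leq N/100\}$, so $w=U+I\sigma$. The function $\sigma$ has spectrum in $\{|\xi|\geq1\}$, and
\begin{equation}\label{eq:sigma}
\Box\sigma=-P_{>1}\big[(u^p-U^p-\tilde v^p)+(\Box\tilde v+\tilde v^p)+(U^p-H)+\mu^2u\big].
\end{equation}
Its datum is $(P_{>1}-P_{>K^3})f$, so $\|\sigma[0]\|^2\leq\gamma/N$.

Let $\EE(t)=\int\frac12(w_t^2+|\nabla w|^2+\mu^2w^2)+\frac1qw^q$ and $\delta=\gamma+1/N$. We have $\|If\|_{\dH^1}^2\leq B^2/N+2\gamma$ and $\mu\leq1/N$. Together with the inequality $\|g\|_{L^q}^q\lesssim\|g\|_{\dot H^{1/2}}^{q-2}\|g\|_{\dot H^1}^2$, this gives $\EE(0)\lesssim_B\delta$.

Let $\eta\in(0,1)$ be a small absolute constant. Assume that on some interval $[0,T']\subset[0,T]$
\begin{equation}\label{eq:boot}
\sup_t\EE(t)+\|w\|_Y^q\leq\eta^q,\qquad \|\sigma\|_q+\sup_t\|\sigma[t]\|\leq\eta .
\end{equation}
The left sides are continuous in $T'$; for $\|w\|_Y$ this follows from \eqref{eq:Y}. We shall prove that they are $O_B(\delta)$ and $O_B(\delta^{1/2})$. For $\gamma$ small and $N_0$ large, \eqref{eq:boot} then holds with $T'=T$. Since $u=w+(1-I)\sigma+\tilde v$, this proves the proposition. All norms below are taken on $[0,T']$. Note that $\|U\|_W\lesssim\eta$ and $\|u\|_W\lesssim_B1$.

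\smallskip
\emph{Step 3: the error $U^p-H$.} Write $U_1=U'+U''$ with $U'=P_{\leq1/16}w$. By \eqref{eq:seed} and \eqref{eq:boot},
$$a_1:=\|U'\|_Y+\|U''\|_\ZZ\lesssim\eta .$$
Let $a_n=\|U_n\|_\ZZ$ for $n\geq2$. Since $P_{>1}(U'^p)=0$, every product which contributes to $U_n$ has a factor in $\ZZ$. Proposition \ref{prop:multi} and causality give
$$a_n\leq C\sum_{n_1+\dots+n_p=n}a_{n_1}\cdots a_{n_p}.$$
The equation $y=x+Cy^p$ has a solution $y(x)$ which is analytic near $0$. Comparing with its Taylor coefficients, we get $a_n\leq(C'\eta)^n$.

The $\ZZ$ norm, multiplied by $T^{1/\nu}$, controls the weak $L^\nu$ norm, and hence the norm of $L^p+L^q$. By Bernstein's inequality in $x$ and H\"older's inequality in $t$,
$$\|U_n\|_{L^p_tL^{2p}_x}\lesssim N^dT^2(C'\eta)^n,\qquad 2\leq n\leq N/200 .$$
The bound on $\EE$ gives the same for $n=1$. Now $U^p-H$ is a sum of at most $N^p$ products $U_{n_1}\cdots U_{n_p}$ with $\sum n_j>N/200$. Since $T\leq2^N$, we can fix $\eta$ so small that
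\begin{equation}\label{eq:exp}
\|U^p-H\|_{L^1_tL^2_x}\lesssim N^p(N^dT^2)^p(C'\eta)^{N/200}\lesssim N^{-1}.
\end{equation}

\smallskip
\emph{Step 4: the remainder $\sigma$.} With $b=|U|+|\tilde v|+|\sigma|$ we have
$$|u^p-U^p-\tilde v^p|\lesssim b^m\big(b^m|\sigma|+|U|b^{m-1}|\tilde v|\big).$$
By \eqref{eq:tail}, $\|Ub^{m-1}\tilde v\|_2\lesssim_BN^{-1}$. By \eqref{eq:boot}, $\|\mu^2P_{>1}u\|_{L^1_tL^2_x}\lesssim_B\mu^2T\leq N^{-2}$. Since $b$ and $\sigma$ lie in $L^q$, lemma \ref{lem:weight} shows that $\|\sigma\|_X$ is finite.

Cut $[0,T']$ into $O_B(1)$ intervals on which $\|\tilde v\|_q\leq\eta$. On such an interval $J=[t_0,t_1]$ we have $\|b\|_W\lesssim\eta$. By lemma \ref{lem:weight}, \eqref{eq:tail2}, \eqref{eq:sigma} and \eqref{eq:exp},
$$\|\sigma\|_{X(J)}\leq C\|\sigma[t_0]\|+C\eta^{2m}\|\sigma\|_{X(J)}+C(B)N^{-1}.$$
For small $\eta$ the middle term is absorbed. Going through the intervals in order, we obtain
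\begin{equation}\label{eq:small}
N\|\sigma\|_X^2\lesssim_B\delta .
\end{equation}

\smallskip
\emph{Step 5: a bound for $w_t$.} We claim that $\|w_t\|_W\lesssim_BN$. If $T'\leq1$, this follows from the bound on $\EE$ and Bernstein's inequality. Otherwise we use
$$|w_t(t,x)|\lesssim\int_{[0,T']\cap[t-\frac1N,t+\frac1N]}\big(N^2|w|+|w_{tt}|\big)(s,x)\,ds$$
and $w_{tt}=\Delta w-\mu^2w-I(u^p)$. The terms which are linear in $w$ contribute $O(N)$ in $W$. The last term contributes $O(N^{-1}\bar u^p)$ pointwise, where
$$\bar u^q=\big(N\one_{|t|\leq1/N}\Psi_N\big)*|u|^q .$$
We have $\|\bar u\|_W\lesssim\|u\|_W$ and $\|\bar u\|_\infty\lesssim N^\alpha\|u\|_W$. Since $\alpha(p-1)=2$, the claim follows.

\smallskip
\emph{Step 6: energy and flux.} We have $\Box w+\mu^2w+w^p=F$, where $F=w^p-I(u^p)$. Let $\vartheta(t,x)$ satisfy $|\vartheta|\leq1$ and have spectrum in $\{|\xi|\leq N/100\}$. We claim that
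\begin{equation}\label{eq:work}
\Big|\iint\vartheta w_tF\Big|\lesssim_B\delta .
\end{equation}
Since $I(U^p)=U^p$ and $I(U^{p-1}\tilde v)=0$, Taylor's formula gives $F=F_1+F_2-IF_3$, where
$$F_1=p\big(U^{p-1}I\sigma-I(U^{p-1}\sigma)\big),$$
$$|F_2|\lesssim(|U|+|I\sigma|)^{2m-1}(I\sigma)^2,\qquad |F_3|\lesssim b^{2m-1}(\sigma^2+\tilde v^2).$$
The functions $\vartheta w_t$ and $I(\vartheta w_t)$ are $O_B(N)$ in $W$. By \eqref{eq:holder} and \eqref{eq:tail}, the terms $F_2$ and $IF_3$ contribute $O_B(N\|\sigma\|_X^2+N^{-1})$ to \eqref{eq:work}.

The commutator $F_1$ does not change if $\sigma$ is replaced by $P_{>N/4}\sigma$. So its spectrum lies in $\{|\xi|\geq N/5\}$, and it is orthogonal to $\vartheta U_t$. We may therefore replace $w_t$ by $I\sigma_t$ in its contribution. Since $\|I\sigma_t\|_*\lesssim N\|\sigma\|_X$, this contribution is $O(N\|\sigma\|_X^2)$ by \eqref{eq:holder}. Now \eqref{eq:work} follows from \eqref{eq:small}.

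The choice $\vartheta=1$, with a time cutoff, gives $\sup_t\EE\lesssim_B\delta$. Next let $\mathcal D$ be a solid forward or backward light cone. The energy identity in $\mathcal D\cap\{0\leq t\leq T'\}$ gives
$$\frac1q\int_{\partial\mathcal D}w^q\,dx\leq\sup_t\EE\pm\iint_{\mathcal D}w_tF,$$
where the sign depends only on the orientation of $\mathcal D$. Let $\varphi(x)=N^d\varphi_1(Nx)$, where $\varphi_1$ is a fixed even Schwartz probability density with spectrum in $\{|\xi|\leq1/100\}$. We average over the spatial translates of $\mathcal D$ with the weight $\varphi$, and apply \eqref{eq:work} to $\vartheta=\varphi*_x\one_{\mathcal D}$. This gives $\int_{\partial\mathcal D}\varphi*_xw^q\,dx\lesssim_B\delta$ for every $\mathcal D$. Finally
$$w^q\lesssim\Psi_N*_xw^q\lesssim\Psi_N*_x\varphi*_xw^q,$$
so $\|w\|_Y^q\lesssim_B\delta$. Together with \eqref{eq:small}, this is the required improvement of \eqref{eq:boot}.
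\end{proof}

\begin{cor}\label{cor:gap}
Let $B,T,K_0\geq1$ and $\mu\in\{0,1\}$. Let $u$ solve \eqref{eq:mu} with a regular datum $f$ such that $\|f\|+\mu\|f_0\|_{L^2}\leq B$. Assume that for each $K\geq K_0$ the solution of $\Box v+v^p=0$ with datum $P_{>K}f$ satisfies $\|v\|_q\leq B$. Then
$$\|u\|_{L^q([-T,T]\times\R^d)}\leq C(B,T,K_0).$$
\end{cor}

\begin{proof}
For $N=2^n$ large, the annulus $2^{N/4}<|\xi|<2^{N/2}$ contains at least $cN/n$ disjoint annuli $\lambda N^{-1}\leq|\xi|\leq\lambda N^{40}$ with $\lambda$ dyadic. If $f$ has squared norm larger than $\gamma/N$ on each of them, it has squared norm at least $c\gamma/n$ on the large annulus. The large annuli are disjoint and $\sum1/n$ diverges. So for each $n_0$ there is $n$, between $n_0$ and a bound depending only on $n_0$ and $B$, for which one of the small annuli carries squared norm at most $\gamma/N$.

With this $\lambda\in[2^{N/4},2^{N/2}]$, consider $u^{1/\lambda}$ on $[0,\lambda T]$. Its mass is $\mu/\lambda$, and the quantity $\mu\|f_0\|_{L^2}^2$ is unchanged by the dilation. If $n_0$ is large in terms of $B$, $T$ and $K_0$, proposition \ref{prop:gap} applies. Negative times follow by reflection.
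\end{proof}

Along a sequence which converges in $\dH^{1/2}$, the tails $P_{>K}f$ are uniformly small for large $K$. By (S3), the assumption on the tails then holds uniformly along the sequence.

\begin{thm}\label{thm:global}
Every $z\in\HH$ has a global solution of \eqref{eq:KG}, which lies in $L^q([-T,T]\times\T^d)$ for all $T$. Hence each $\Phi_t$ satisfies (H1).
\end{thm}

\begin{proof}
Approximate $z$ by smooth data. Lift them to $\R^d$ and multiply them by a fixed smooth compactly supported function, equal to $1$ for $|x|\leq T+10$. On distributions supported in a fixed ball, the norms of $H^{-1/2}$ and $\dot H^{-1/2}$ are equivalent, since $d\geq2$. So we obtain regular data which converge in $\dH^{1/2}$ and whose first components are bounded in $L^2$. By corollary \ref{cor:gap} and finite speed of propagation, the smooth solutions on the torus are bounded in $L^q([-T,T]\times\T^d)$. By (S2) they converge to a solution with datum $z$.
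\end{proof}

\subsection{Verification of (H2)}

On a ball of $\HH$ the tails are not small. To use corollary \ref{cor:gap} there, we need the following result.

\begin{thm}\label{thm:euclid}
For every $f\in\dH^{1/2}(\R^d)$, the equation $\Box u+u^p=0$ has a global solution with $u[0]=f$. If $\|f\|\leq B$, then $\|u\|_{L^q(\R^{1+d})}\leq C(B)$.
\end{thm}

By \eqref{eq:str}, this bound implies that $u$ scatters in $\dH^{1/2}$ as $t\to\pm\infty$. We first prove that the norm is finite.

\begin{lem}\label{lem:penrose}
Every $f\in\dH^{1/2}$ has a solution $u\in L^q(\R^{1+d})$ of $\Box u+u^p=0$.
\end{lem}

\begin{proof}
We use the Penrose transform; see \cite[section 3]{N1}. For each pole $X_0\in S^d$, it identifies $\R^{1+d}$ conformally with the set
$$\{(\tau,X)\in\R\times S^d : |\tau|+\operatorname{dist}(X,X_0)<\pi\}.$$
Dividing $u$ by the power $\alpha$ of the conformal factor preserves the $L^q$ norm and turns the equation into
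$$V_{\tau\tau}-\Delta_{S^d}V+\alpha^2V+V^p=0 .$$
At time $0$ it gives an isomorphism of $\dH^{1/2}$ with $(H^{1/2}\times H^{-1/2})(S^d)$, under which smooth data on the sphere correspond to regular data.

Let $V_n$ be smooth solutions on $\R\times S^d$ whose data converge in this space. By corollary \ref{cor:gap} and (S2), they converge in $L^q$ on compact subsets of each of the sets above. Finitely many such subsets cover $[-\frac\pi2,\frac\pi2]\times S^d$, so $V_n$ converges in $L^q$ there.

The same covering gives the $L^q$ Strichartz estimate for free waves on $[-\frac\pi2,\frac\pi2]\times S^d$. By its dual and Duhamel's formula, the data $V_n[\pm\frac\pi2]$ converge. Repeating the argument from these two times, we find that $V_n$ converges in $L^q([-\pi,\pi]\times S^d)$. It remains to choose data converging to the image of $f$ and to return to $\R^{1+d}$.
\end{proof}

By a \emph{free wave} we mean a solution of $\Box\phi=0$ with $\|\phi\|:=\|\phi[0]\|<\infty$. Let $\mathcal G$ be the group generated by translations, dilations and Lorentz transformations which preserve the direction of time. It acts isometrically on free waves and on $L^q$. The profile decomposition of Ramos \cite{Ra}, valid for $d\geq2$, has the following consequence.
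\begin{itemize}
\item[(P)] If $\phi_n$ is a bounded sequence of free waves and $\|\phi_n\|_q\not\to0$, there are $g_n\in\mathcal G$ such that a subsequence of $g_n\phi_n$ has a nonzero weak limit.
\end{itemize}

The group $\mathcal G$ moves the initial hyperplane, so we enlarge the class of problems. Let $\OO$ consist of $\emptyset$, $\R^{1+d}$ and the half-spaces $\{t>\ell\cdot x+c\}$ with $|\ell|\leq1$. This family is invariant under $\mathcal G$, and it is sequentially compact for almost everywhere convergence of indicator functions. For a free wave $\phi$ and $\Omega\in\OO$, \emph{problem} $(\phi,\Omega)$ is
$$u=\phi-\Box^{-1}(\one_\Omega u^p),\qquad u\in L^q(\R^{1+d}).$$
These problems are permuted by $\mathcal G$. The operator $\Box^{-1}:L^{q'}\to L^q$ is bounded and causal. Cutting time into intervals therefore shows that solutions are unique and stable. Precisely, suppose that $\|\tilde u\|_q\leq B$ and that $\tilde u$ solves the equation up to an error which is small in $L^q$ in terms of $B$. Then there is a solution of norm at most $B+1$.

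\begin{lem}\label{lem:half}
Each problem $(\phi,\Omega)$ with $\Omega\in\OO$ has a solution.
\end{lem}

\begin{proof}
The case $\Omega=\emptyset$ is trivial. The case $\Omega=\{t>0\}$ is lemma \ref{lem:penrose}, and the cases $|\ell|<1$ follow by symmetry. If $\Omega=\R^{1+d}$, we solve by contraction for $t\leq-T$ with $T$ large, and continue by lemma \ref{lem:penrose}.

Up to symmetry, the remaining case is $\Omega=\{t>x_1\}$. Use the coordinates $a=t-x_1$, $b=t+x_1$ and $x'=(x_2,\dots,x_d)$, in which $Q=ab-|x'|^2$. The map
$$\kappa(a,b,x')=\Big(-\frac1a,\ b-\frac{|x'|^2}a,\ \frac{x'}a\Big)$$
sends $\{a>0\}$ onto $\{a<0\}$ and has Jacobian $a^{-d-1}$. It preserves the causal order, and
$$Q(\kappa y_1-\kappa y_2)=\frac{Q(y_1-y_2)}{a_1a_2}.$$
So $\mathcal Tu=a^{-\alpha}u\circ\kappa$ is an isometry from $L^q(\{a<0\})$ onto $L^q(\Omega)$. The kernel of $\Box^{-1}$ is a multiple of $\one_{t>0}Q_+^{-1/2}$ if $d=2$ and of $\one_{t>0}\delta(Q)$ if $d=3$. It is homogeneous of degree $-\alpha$ in $Q$, so a change of variables gives
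$$\mathcal T\,\Box^{-1}(u^p)=\Box^{-1}\big(\one_\Omega(\mathcal Tu)^p\big)\quad\text{on }\Omega .$$

Parametrizing the Fourier cone by null coordinates, we see that the free waves are the functions
$$\phi=\operatorname{Re}\int_0^\infty e^{-isb}\,\psi_s(a,x')\,\frac{ds}{\sqrt s},\qquad 4is\,\partial_a\psi_s+\Delta_{x'}\psi_s=0,$$
with $\|\phi\|^2=c\int_0^\infty\|\psi_s(a)\|_{L^2}^2\,ds$. In this representation $\mathcal T$ replaces $\psi_s$ by $a^{-\alpha}e^{is|x'|^2/a}\psi_s(-1/a,x'/a)$. This is the pseudoconformal transformation, which is unitary on $L^2$ solutions of the Schr\"odinger equation. Hence $\phi=\mathcal T\tilde\phi$ on $\Omega$ for some free wave $\tilde\phi$. Let $\tilde u$ solve $(\tilde\phi,\R^{1+d})$. The function equal to $\mathcal T\tilde u$ on $\Omega$ and to $\phi$ elsewhere solves $(\phi,\Omega)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:euclid}]
Let $B_c$ be the supremum of the $B$ such that the solutions of all problems $(\phi,\Omega)$ with $\|\phi\|\leq B$ are uniformly bounded in $L^q$. By stability, $B_c>0$. Suppose that $B_c<\infty$. Then there are solutions $u_n$ of problems $(\phi_n,\Omega_n)$ with $\limsup\|\phi_n\|\leq B_c$ and $\|u_n\|_q\to\infty$. By stability, $\|\phi_n\|_q\not\to0$. By (P) we may assume that $\phi_n\rightharpoonup\phi\neq0$, and that $\one_{\Omega_n}\to\one_\Omega$ almost everywhere with $\Omega\in\OO$.

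We have $\limsup\|\phi_n-\phi\|^2\leq B_c^2-\|\phi\|^2$. So the solutions $v_n$ of $(\phi_n-\phi,\Omega_n)$ are bounded in $L^q$, and $v_n[t]$ is bounded in $\dH^{1/2}$ by \eqref{eq:str}. By Rellich's theorem, a subsequence converges almost everywhere. The limit solves $(0,\Omega)$, so it is zero.

Let $u$ solve $(\phi,\Omega)$. For $1\leq j\leq p-1$, the sequence $|v_n|^{jq'}$ tends weakly to $0$ in $L^{p/j}$, so $\|u^{p-j}v_n^j\|_{q'}\to0$. Therefore
$$\one_{\Omega_n}(u+v_n)^p-\one_\Omega u^p-\one_{\Omega_n}v_n^p\longrightarrow0\quad\text{in }L^{q'} .$$
Thus $u+v_n$ solves $(\phi_n,\Omega_n)$ up to an error which tends to zero. By stability $u_n$ is bounded, which is a contradiction. Hence $B_c=\infty$. We conclude by taking $\Omega=\{t>0\}$ and reversing time.
\end{proof}

\begin{prop}\label{prop:H2}
For all $B,T>0$, the solutions of \eqref{eq:KG} with $\|z(0)\|_\HH\leq B$ satisfy
$$\|u\|_{L^q([-T,T]\times\T^d)}+\sup_{|t|\leq T}\|z(t)\|_\HH\leq C(B,T).$$
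\end{prop}

\begin{proof}
By continuity of the flow we may assume that the datum is smooth. Lift it and cut it off as in theorem \ref{thm:global}. The resulting datum satisfies $\|f\|+\|f_0\|_{L^2}\leq C(T)B$. Since $\|P_{>K}f\|\leq\|f\|$, theorem \ref{thm:euclid} supplies the assumption of corollary \ref{cor:gap} with $K_0=1$. This bounds the first term, and \eqref{eq:str} bounds the second.
\end{proof}

In particular $\Phi_t$ satisfies (H2).

\subsection{Verification of (H3)}

\begin{prop}\label{prop:H3}
If $\|z\|_\HH\leq B$, $|t|\leq T$ and $0\leq s\leq\frac16$, then $d\Phi_t(z)$ and its inverse have norm at most $C(B,T)$ on $\HH_s$.
\end{prop}

\begin{proof}
These operators are the flows of \eqref{eq:lin} from $0$ to $t$ and from $t$ to $0$. By proposition \ref{prop:H2}, the potential $pu^{p-1}$ is bounded in $L^{\alpha+1}([-T,T]\times\T^d)$ in terms of $B$ and $T$. We apply (S1) at the regularity $\frac12+s\in[\frac12,\frac23]$.
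\end{proof}

All three assumptions of theorem \ref{thm:abstract} hold for $\Phi_t$, and theorem \ref{thm:main} follows.

\end{document}
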